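\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\ph}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Curvature and Quantum Uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
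We prove a uniformization theorem for the quantized curvature equation on an arbitrary open Riemann surface, for every coupling $\ga\in(0,2)$. The Liouville action has a Gibbs measure if and only if the surface is covered by the disk, and there is then a largest one. It has a Gibbs measure whose random metric is almost surely complete if and only if, in addition, the surface has no punctures. The complete measure is unique. No hypothesis is made on the topology of the surface or on the growth of the field.
\end{abstract}

\section{Introduction}

Let $M$ be a connected, noncompact Riemann surface, and let $D_r=\{|z|<r\}$. A conformal metric $e^{2u}|dz|^2$ on $M$ has curvature $-1$ when
\begin{equation}\label{1.1}
\Delta u=e^{2u}.
\end{equation}
Mazzeo and Taylor \cite{MT} treat this equation on general $M$ by driving boundary values to $+\infty$ on subdomains and then exhausting. They arrive at the following form of the uniformization theorem. A solution exists exactly when $D_1$ covers $M$. The largest solution is then the Poincar\'e metric $\lambda^2|dz|^2$, and no other solution is complete.

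Equation (\ref{1.1}) is the Euler--Lagrange equation of the Liouville action. Polyakov's quantization \cite{Po} replaces its solution by a random field $\ph$ with formal law
\begin{equation}\label{1.2}
\exp\Bigl(-\frac1{4\pi}\int|\nabla\ph|^2-\int e^{\ga\ph}\Bigr)\,\mathcal D\ph .
\end{equation}
This has been made rigorous on the sphere and torus with marked points \cite{DKRV,DRV}, on closed surfaces of higher genus \cite{GRV}, and on compact surfaces with Neumann boundary conditions \cite{HRV,W}. On a closed surface without marked points, the measure is finite exactly when the genus is at least two. These constructions depend on compactness: they start from a global free field and control its constant mode by the Gauss--Bonnet formula. Our purpose is to settle existence, completeness and uniqueness on all open surfaces.

Fix $\ga\in(0,2)$ and put $Q=2/\ga+\ga/2$. A {\it field} on $M$ consists of a distribution $\ph_z$ for each holomorphic coordinate $z$, subject to
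\begin{equation}\label{1.3}
\ph_z=\ph_w+Q\log|dw/dz|.
\end{equation}
For instance, $Q\log\lambda$ is a field. A {\it region} is a smoothly bounded open set $\Om\Subset M$, not necessarily connected. Write its Dirichlet Green function as
\[
G_\Om(x,y)=-\log|x-y|+\log R_\Om(x)+o(1),\qquad y\to x.
\]
Let $X_\Om$ be the Gaussian free field with covariance $G_\Om$, extended by zero. We use $\PP_0,\EE_0$ for its law and expectation. If $h$ is a smooth field on $\Om$, the area measure of $\ph=h+X_\Om$ is the Gaussian multiplicative chaos
\[
\cA_\ph=e^{\ga h}R_\Om^{\ga^2/2}:\!e^{\ga X_\Om}\!:dx .
\]
It is independent of the coordinate, since $\ga Q=2+\ga^2/2$. Call $h$ {\it admissible} if
\[
N_\Om(h)=\int_\Om e^{\ga h}R_\Om^{\ga^2/2}\,dx<\infty .
\]
For such $h$, let $P_{\Om,h}$ be the law of $\ph$ under the probability measure $Z^{-1}e^{-\cA_\ph(\Om)}\,\PP_0$. For harmonic $h$ this is (\ref{1.2}) with boundary data $h$.

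\medskip\noindent
{\bf Definition.} A {\it Liouville measure} on $M$ is a probability measure on fields whose restriction to each region $\Om$ is a mixture of measures $P_{\Om,h}$, with $h$ harmonic and admissible.
\medskip

\noindent This is the Dobrushin--Lanford--Ruelle condition for (\ref{1.2}). Such a field determines a length metric on $M$, the Liouville quantum gravity metric of \cite{DDDF,GM1}; see \S6. We call the measure {\it complete} if this metric is almost surely complete. A {\it puncture} is an end conformal to a punctured disk.

\begin{theorem}\label{t1}
The surface $M$ carries a Liouville measure if and only if $D_1$ covers $M$. In that case there is a unique Liouville measure $\nu_M$ that stochastically dominates all the others. Its mean $m_M$ satisfies
\begin{equation}\label{1.4}
|m_M-Q\log\lambda|\le C\max(1,1/\mathrm{inj}),
\end{equation}
where $\mathrm{inj}$ is the pointwise injectivity radius of the Poincar\'e metric and $C$ depends only on $\ga$.
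\end{theorem}

\begin{theorem}\label{t2}
The surface $M$ carries a complete Liouville measure if and only if $D_1$ covers $M$ and $M$ has no punctures. In that case $\nu_M$ is the only one.
\end{theorem}

The obstruction at punctures has no classical counterpart, since a hyperbolic cusp is complete. When $M$ has finite genus, the bare existence of a Liouville measure can also be obtained by restricting the measures of \cite{DKRV,DRV,GRV}. Existence in infinite genus, and the statements on nonexistence, maximality, completeness and uniqueness, appear to be new. The infinite-volume construction in \cite{AH} requires a mass term, which destroys conformal covariance. We use the classical uniformization theorem and do not reprove it.

The scheme of monotonicity, barriers and exhaustion is taken from \cite{MT}. Section 2 supplies convexity and a comparison principle. In \S3 we prove an interior bound of Keller--Osserman type, which leads in \S4 to the maximal measure and to nonexistence on $\CC$ and $\CC\setminus\{0\}$. The main difficulty is the lower bound in \S5. The mean of the field satisfies no closed equation, and the constant mode may have very large variance. Nevertheless, log-concavity allows a maximum principle argument in the manner of Ahlfors \cite{Ah}. The three parts of Theorem \ref{t2} are proved in \S\S6--8.

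Here are some special cases.
\begin{itemize}
\item The plane and the cylinder have no Liouville measure. The absence of a translation invariant vacuum was argued on physical grounds in \cite{DJ}.
\item The disk has exactly one complete Liouville measure. It is M\"obius invariant, so its mean is $Q\log\lambda$ plus a constant. A theory on the hyperbolic plane was proposed in \cite{ZZ}; we do not address the formulas predicted there.
\item A domain in the Riemann sphere, other than the sphere itself, has a Liouville measure exactly when it omits at least three points. It has a complete one exactly when its complement has no isolated points.
\item Every infinite covering of a closed surface of genus at least two has a unique complete Liouville measure, which is invariant under deck transformations.
\end{itemize}

\section{Smoothly bounded regions}

By \cite{GN} there is a holomorphic immersion $z:M\to\CC$. Unless another chart is named, we use it to regard fields as distributions. Positive constants $C,c$ depend only on $\ga$, unless we say otherwise.

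Put $\|f\|^2=\frac1{2\pi}\int|\nabla f|^2$. For $f\in H^1_0(\Om)$ the corresponding pairing $(X_\Om,f)$ is Gaussian, with variance $\|f\|^2$. We use the following standard properties of $\cA=\cA_\ph$; see \cite{Be,DS,RV}. It is the limit in probability of
\begin{equation}\label{2.1}
R_\Om^{\ga^2/2}\exp\bigl(\ga\ph_\ep-\tfrac{\ga^2}2\operatorname{Var}_0\ph_\ep\bigr)\,dx,
\end{equation}
where $\ph_\ep$ is a mollification. It is a local function of $\ph$, with $\cA_{\ph+f}=e^{\ga f}\cA_\ph$ for continuous $f$. Its expectation is $e^{\ga h}R_\Om^{\ga^2/2}dx$, it has no atoms, and $\EE_0\,\cA(B)^{-1}<\infty$ for every disk $B$. If $X_k$ is the projection of $X_\Om$ to a finite-dimensional subspace of $H^1_0(\Om)$, then
\begin{equation}\label{2.2}
\EE_0[\cA(E)\,|\,X_k]=\int_E R_\Om^{\ga^2/2}\exp\bigl(\ga h+\ga X_k-\tfrac{\ga^2}2\EE_0X_k^2\bigr)\,dx .
\end{equation}

For open $E\subset\Om$, let $P^E_{\Om,h}$ be defined like $P_{\Om,h}$, but with the weight $e^{-\cA(E)}$. Put $F^E_\Om(h)=-\log\EE_0e^{-\cA(E)}$. Jensen's inequality gives $F^E_\Om\le N_\Om$.

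If $\Om'\Subset\Om$ is a region, then $X_\Om=X_{\Om'}+H$, where $H$ is independent of $X_{\Om'}$ and harmonic in $\Om'$, with $\operatorname{Var}_0H(x)=\log(R_\Om/R_{\Om'})(x)$. Conditioning on $H$ yields the Markov property: if $\Om'\subset E$, then
\begin{equation}\label{2.3}
P^E_{\Om,h}\big|_{\Om'}=\EE\,P_{\Om',h'},\qquad h'=(h+H)|_{\Om'},
\end{equation}
where the expectation is taken with the weight. Here $h'$ is almost surely admissible. In particular, $P^E_{\Om,h}$ is a Liouville measure on $E$ if $h$ is harmonic there. By the same decomposition and the Cameron--Martin theorem, all these measures have the same null sets on a common relatively compact open subset. Events and functions depending only on such a subset are called {\it local}.

\begin{lemma}\label{l2.1}
Let $h$ be admissible.
\begin{itemize}
\item[a)] The function $F^E_\Om$ is convex.
\item[b)] Under $P^E_{\Om,h}$, each $W=(X_\Om,f)$ has a log-concave law, and $\EE e^{W-\EE W}\le e^{\|f\|^2/2}$.
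\item[c)] Under $P_{\Om,h}$, write $m=\EE\ph$ and $n\,dx=\EE\cA$. Then $m$ is continuous, and
\begin{equation}\label{2.4}
m=h-\ga G_\Om n,\qquad \Delta m=\Delta h+2\pi\ga n,\qquad n\le e^{\ga m}R_\Om^{\ga^2/2}.
\end{equation}
\item[d)] If $h$ is subharmonic and $E=\Om$, then in (\ref{2.3}), with $t=\sup_{\Om'}m$,
\begin{equation}\label{2.5}
m\le\EE h'\le t,\qquad \EE N_{\Om'}(h')\le e^{\ga t}\int_{\Om'}R_\Om^{\ga^2/2}\,dx .
\end{equation}
\end{itemize}
\end{lemma}

\pf Take increasing finite-dimensional subspaces containing $f$, with dense union. The expression (\ref{2.2}) is jointly convex in $(h,X_k)$ and converges to $\cA(E)$ in $L^1$. With it in place of $\cA(E)$, a) and the log-concavity in b) follow from Pr\'ekopa's theorem that marginals of log-concave functions are log-concave. The exponential bound follows from the Brascamp--Lieb inequality \cite{BL}: a log-concave weight on a Gaussian measure does not increase the variance of a linear functional. One applies this with the additional weight $e^{tW}$ and integrates twice in $t$. All three statements pass to the limit.

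Since the weight is bounded, $n$ exists and is integrable and locally bounded. For bounded continuous $f\in H^1_0$, differentiating the Cameron--Martin formula gives
\begin{equation}\label{2.6}
\EE(X_\Om,f)=-\ga\int fn\,dx .
\end{equation}
This proves the two identities in (\ref{2.4}). The inequality follows from b), (\ref{2.1}) and Fatou's lemma.

Finally, $H(x)$ corresponds to $f=G_\Om(x,\cdot)-G_{\Om'}(x,\cdot)$, so (\ref{2.6}) gives $\EE h'=m+\ga G_{\Om'}n$. This function is subharmonic and equals $m$ on $\pa\Om'$. The first part of (\ref{2.5}) follows, and b), applied to $\ga H(x)$, gives the second.
\epf

We recall that a real random variable $W$ with log-concave law has exponential tails, and that
\begin{equation}\label{2.7}
\PP(|W|\le A)\ge a>0\ \Longrightarrow\ \EE W^2\le C(A,a);
\end{equation}
cf.\ \cite{Bo}. By the Paley--Zygmund inequality, the hypothesis of (\ref{2.7}) follows from a positive lower bound on $\EE e^{\theta W}$ and an upper bound on $\EE e^{2\theta W}$, for fixed $\theta>0$. A weak limit of log-concave laws is log-concave, and the means converge.

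Call a measurable function $\Phi$ of the field {\it increasing} if $\Phi(\ph+f)\ge\Phi(\ph)$ almost surely, for each compactly supported Lipschitz $f\ge0$. Write $\nu\preceq\nu'$ if $\nu(\Phi)\le\nu'(\Phi)$ for all bounded, local, increasing $\Phi$. The next lemma replaces the maximum principle. Its proof adapts the lattice method of \cite{GRS}.

\begin{lemma}\label{l2.2}
Bounded increasing functions have nonnegative covariance under $P^E_{\Om,h}$. Hence, if $E'\subset E$ and $0\le\eta\in C_0^\infty(\Om)$,
\begin{equation}\label{2.8}
P^E_{\Om,h}\preceq P^{E'}_{\Om,h},\qquad P^E_{\Om,h}\preceq P^E_{\Om,h+G_\Om\eta}.
\end{equation}
\end{lemma}

\pf For large $k$, the grid $2^{-k}\ZZ^2$ lifts by $z$ to a square grid near $\overline\Om$. Let $e_i$ be the piecewise bilinear hat functions supported in $\Om$. Their spans increase with $k$ and have dense union in $H^1_0(\Om)$. Write $X_k=\sum x_ie_i$, and put $a_T=\EE_0[\cA(T\cap E)|X_k]$ for each square $T$. By (\ref{2.2}),
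\[
\pa_ia_T\ge0,\qquad 0\le\pa_i\pa_ja_T\le\ga^2a_T .
\]
Set $t_0=1/(24\pi\ga^2)$. Choose a smooth, concave, nondecreasing $\vartheta$ with $\vartheta(t)=t$ for $t\le t_0$, and constant for $t\ge2t_0$. For distinct vertices $i,j$ of $T$,
\[
\pa_i\pa_j\vartheta(a_T)\le\frac1{12\pi},\qquad
\frac1{2\pi}\int_T\nabla e_i\cdot\nabla e_j\le-\frac1{12\pi},
\]
the last integral being $-1/6$ or $-1/3$. Thus the logarithm of the density
$\exp(-\frac12\|X_k\|^2-\sum_T\vartheta(a_T))$
has nonnegative mixed derivatives. By the FKG inequality \cite{FKG,GRS}, nondecreasing functions of $(x_i)$ have nonnegative covariance for this density. We apply this to $\EE_0[\Phi|X_k]$ and $\EE_0[\Psi|X_k]$, where $\Phi,\Psi$ are increasing.

For fixed $l$, martingale convergence shows that $\limsup_k\max_Ta_T$ is at most the largest mass $\cA(S\cap E)$ of a square $S$ of side $2^{-l}$. As $\cA$ is finite and has no atoms, $\max_Ta_T\to0$. Hence $\sum_T\vartheta(a_T)\to\cA(E)$ almost surely, and bounded convergence proves the first assertion. The two comparisons follow by weighting with $e^{-\cA(E\setminus E')}$ and $e^{\langle\ph,\eta\rangle}$.
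\epf

\section{Interior estimates}

The classical barrier, the Poincar\'e metric of a small disk, is not available to us. In its place we show that a large value of the mean forces a larger value very close by.

\begin{proposition}\label{p3.1}
If $h$ is subharmonic and admissible on $D_3$, the mean of $P_{D_3,h}$ satisfies $m\le C$ on $D_{5/2}$.
\end{proposition}

\pf Suppose $|x|\le11/4$ and $a=m(x)$ is large. Let $B$ be the disk of radius $r=e^{-a/(2Q)}$ about $x$, and $B'$ the concentric disk of radius $r/2$. Apply (\ref{2.3}) with $\Om'=B$. By convexity,
\[
F^B_B(h')\ge F^{B'}_B(h')\ge F^{B'}_B(a)+\ga\int_{B'}(h'-a)\,n_a\,dx,
\]
where $n_a$ is the mean area density of $P^{B'}_{B,a}$. The last integral has nonnegative expectation, because $n_a$ is radial, $\EE h'\ge m$, and $m$ is subharmonic. Also, $e^{-\cA}\le\cA^{-1}$ and scaling give
\[
F^{B'}_B(a)\ge\ga(a+Q\log r)-C=\ga a/2-C.
\]
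In the other direction, put $t=\sup_Bm$. Convexity along constants gives
\[
F^B_B(h')\le F_B^B(h'-t)+\ga t\,\EE_{h'}\cA(B)\le e^{-\ga t}N_B(h')+\ga t\,\EE_{h'}\cA(B),
\]
where $\EE_{h'}$ refers to $P_{B,h'}$. Taking expectations and using (\ref{2.5}), we obtain
\[
t\int_Bn\,dx\ge a/2-C .
\]
So either $t\ge a+1$ or $\int_Bn\ge1/4$. In the second case, (\ref{2.4}) shows that the average of $m$ on the circle of radius $2r$ about $x$ is at least $a+(\ga\log2)/4$. In both cases there is a point $x'$ with
\[
|x'-x|\le2e^{-m(x)/(2Q)},\qquad m(x')\ge m(x)+\ga/8 .
\]
If $m$ were large enough at a point of $D_{5/2}$, iteration would give a sequence in $D_{11/4}$ along which $m\to\infty$. This contradicts continuity.
\epf

Fix a radial probability density $\rho\in C_0^\infty(D_{1/2})$, and set $Y(z)=\langle\ph,\rho(\cdot-z)\rangle$.

\begin{corollary}\label{c3.2}
For any mixture of measures $P_{D_3,h}$ with $h$ subharmonic, and for $|z|\le2$ and $0<\theta\le\ga$,
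\begin{equation}\label{3.1}
\EE e^{2\theta Y(z)}\le C,\qquad n(z)\le C\,\EE e^{\theta Y(z)}\le C\quad\mbox{a.e.}
\end{equation}
The constants do not depend on $\theta$.
\end{corollary}

\pf It suffices to treat one $h$. The first bound follows from Proposition \ref{p3.1} and Lemma \ref{l2.1} b). For the second, $n\le Ce^{\ga m}\le Ce^{\theta m}$, and $m(z)\le\EE Y(z)$ by subharmonicity. Now use Jensen's inequality.
\epf

Convergence of measures will mean convergence of the probability of every local event. It preserves the order $\preceq$.

\begin{proposition}\label{p3.3}
Let $\nu_j$ be Liouville measures on open sets increasing to a connected open set $U$. Suppose $\langle\ph,\eta\rangle$ is bounded below in probability, uniformly in $j$, for some probability density $\eta\in C_0^\infty(U)$. Then a subsequence converges to a Liouville measure on $U$.
\end{proposition}

\pf Take connected regions $\Om''\Subset\Om'\Subset\Om\Subset U$ containing the support of $\eta$. By (\ref{2.3}) and Proposition \ref{p3.1}, the means of the measures $P_{\Om,h}$, with $h$ harmonic, are uniformly bounded above on $\Om'$. By (\ref{2.5}) we can therefore write
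\[
\nu_j|_{\Om'}=\int P_{\Om',h}\,d\pi'_j(h),\qquad \sup_j\int N_{\Om'}\,d\pi'_j<\infty .
\]
Outside a set of small $\pi_j'$-measure we have $N_{\Om'}(h)\le A$, so that the normalized weight is at most $e^A$. The hypothesis then shows that $\langle h,\eta\rangle\ge-A'$ outside another set of small measure. The first bound controls $h$ from above on compact sets, since $e^{\ga h}$ is subharmonic. By Harnack's inequality, the two bounds together confine $h$ to a compact family of harmonic functions.

Now apply (\ref{2.3}) to $\Om''\Subset\Om'$, obtaining mixing measures $\pi_j''$. Let $\chi\in C_0^\infty(\Om')$ equal $1$ near $\overline{\Om''}$. Shifting $X_{\Om'}$ by $\chi h$ changes $H|_{\Om''}$ to $(h+H)|_{\Om''}$. For $h$ in the compact family, the Cameron--Martin densities of these shifts are bounded in $L^2$. Hence the $\pi_j''$ have uniformly integrable densities with respect to the Gaussian law of $H|_{\Om''}$. By the Dunford--Pettis theorem, a subsequence converges on all measurable sets, to $\pi''$ say. Then $\nu_j|_{\Om''}\to\int P_{\Om'',h}\,d\pi''$ on all events. A diagonal argument finishes the proof.
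\epf

\section{The quantum dichotomy}

For a test density $\eta$ put
\[
V(\eta)=\sup\{\langle f,\eta\rangle^2: f\in C_0^\infty(M),\ \|f\|\le1\}\in[0,\infty].
\]
Call a measure on fields {\it regular} if every $\langle\ph,\eta\rangle$ has a log-concave law and, with $m$ the mean,
\begin{equation}\label{4.1}
\EE\exp\langle\ph-m,\eta\rangle\le e^{V(\eta)/2}.
\end{equation}
The measures $P^E_{\Om,h}$ are regular, and so are limits of regular measures. For a regular Liouville measure, averaging (\ref{2.4}) gives
\begin{equation}\label{4.2}
\Delta m=2\pi\ga n .
\end{equation}
By (\ref{3.1}), $n$ is locally bounded, so $m$ is $C^1$.

Choose connected regions $\Om_k\Subset\Om_k'\Subset\Om_{k+1}$ exhausting $M$.

\begin{lemma}\label{l4.1}
There is a regular Liouville measure $\beta_k$ on $\Om_k$ that dominates the restriction of every Liouville measure defined near $\overline{\Om_k'}$.
\end{lemma}

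\pf Write $E=\Om_k$ and $\Om=\Om_k'$. Take $\chi\in C_0^\infty(\Om)$ equal to $1$ near $\overline E$. Take $0\le\eta\in C_0^\infty(\Om\setminus\overline E)$, positive on the support of $\nabla\chi$. The measures $P^E_{\Om,aG_\Om\eta}$ are Liouville measures on $E$, and increase with $a$. By Proposition \ref{p3.3} they have a subsequential limit $\beta_k$ as $a\to\infty$, which dominates them all.

Let $h$ be harmonic and admissible on $\Om$. Then $\chi h=G_\Om\eta_0$, where $\eta_0=-\Delta(\chi h)/2\pi\le a\eta$ for large $a$. By (\ref{2.8}), after restriction to $E$,
\[
P_{\Om,h}\preceq P^E_{\Om,h}=P^E_{\Om,\chi h}\preceq P^E_{\Om,aG_\Om\eta}\preceq\beta_k .
\]
Now average over $h$.
\epf

In particular $\beta_{k+1}\preceq\beta_k$ on $\Om_k$. The following is the analogue of \cite[Proposition 7.1]{MT}.

\begin{proposition}\label{p4.2}
Exactly one of the following holds.
\begin{itemize}
\item[1)] The $\beta_k$ converge to a regular Liouville measure $\nu_M$, which dominates every Liouville measure on $M$.
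\item[2)] There is no Liouville measure on $M$.
\end{itemize}
The first case holds if some average $\langle\ph,\eta\rangle$, as in Proposition \ref{p3.3}, is bounded below in probability under the $\beta_k$. The second holds if $D_1$ does not cover $M$.
\end{proposition}

\pf If such an average is bounded below, Proposition \ref{p3.3} gives subsequential limits, and each dominates every Liouville measure. Two measures that dominate each other agree on finite intersections of events $\{\langle\ph,\eta\rangle>a\}$ with $\eta\ge0$, and so coincide. This gives 1). Conversely, any Liouville measure on $M$ supplies the required lower bound.

If $D_1$ does not cover $M$, then $M$ is $\CC$ or $\CC/\ZZ$. Suppose 1) holds. In the flat coordinate, the mean of $\nu_M$ is subharmonic by (\ref{4.2}) and bounded above by Proposition \ref{p3.1}. It is therefore constant, and $n=0$. This is impossible, since $\cA$ charges every open set.
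\epf

\section{Surfaces covered by the disk}

From now on $M$ has a Poincar\'e metric $g=\lambda^2|dz|^2$. We recall its thick-thin decomposition; cf.\ \cite[Chapter 4]{Bu}. A simple closed geodesic of length $l<1$ has a collar in which
\[
g=T^{-2}(d\alpha^2+dt^2),\qquad \alpha\in\RR/\ZZ,\quad 0<t<\pi/l,\quad T=l^{-1}\sin lt .
\]
At a puncture the same formula holds with $T=t$. The cylinders $\{T>1\}$ are embedded and disjoint. The injectivity radius is comparable to $1/T$ on them, and is bounded below elsewhere.

Choose a smooth nondecreasing function of $T$ that equals $1$ exactly when $T\le2$, and equals $T$ for $T\ge3$. Extend it by $1$ to a function $\tau$ on $M$. Since $\Delta T\le0$ and $|\nabla T|_g\le T$,
\[
\tau\asymp\max(1,1/\mathrm{inj}),\qquad |\nabla\tau|_g\le C\tau,\qquad\Delta_g\tau\le C .
\]
So for a small $\ep=\ep(\ga)>0$ the field
\begin{equation}\label{5.1}
s=Q\log\lambda-\ep\tau\qquad\mbox{satisfies}\qquad\Delta s\ge\tfrac12Q\lambda^2 .
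\end{equation}

We write $\dist$ for distance in the complete metric $\hat g=\tau^2g$. On the cylinders, $\hat g$ is comparable to $d\alpha^2+dt^2$. Let $M_0=\{\tau=1\}$. Then $\dist(x,M_0)\le C\tau(x)$.

For $x\in M$ choose a covering $p_x:D_1\to M$ with $p_x(0)=x$, and put $\psi_x(z)=p_x(\kappa z/\tau(x))$. If the absolute constant $\kappa$ is small, $\psi_x$ is injective on $D_4$, and there $\psi_x^*\hat g\asymp|dz|^2$. A superscript $x$ denotes a field or density written in this chart. Thus
\begin{equation}\label{5.2}
\lambda^x\asymp\tau(x)^{-1},\qquad s^x(0)=-\ep\tau(x)-Q\log\tau(x)+O(1).
\end{equation}
Let $Y_x(z)$ be the average $Y(z)$ of $\ph^x$, and put $Y_x=Y_x(0)$. For a function $f$, let $f_x(z)$ be the same average of $f\circ\psi_x$. Call a region {\it full} if its complement has no compact component. Such regions exhaust $M$.

\begin{lemma}\label{l5.1}
For $f\in C_0^\infty(M)$ and $|z|\le2$,
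\[
|f_x(z)-f_y(0)|^2\le C(1+\dist(x,y))\|f\|^2 .
\]
If $f$ is supported in a full region $\Om$, then $|f_x(0)|^2\le C(1+\dist(x,M\setminus\Om))\|f\|^2$.
\end{lemma}

\pf Place charts at small, equal spacing along a minimizing $\hat g$-geodesic from $x$ to $y$. They have bounded overlap. The Poincar\'e inequality controls the difference of consecutive averages, and the Cauchy--Schwarz inequality gives the first bound. If $y\notin\Om$, then $M\setminus\Om$ meets every circle $\psi_y(\{|z|=r\})$ with $r<1$. Integration along these circles gives $|f_y(0)|\le C\|f\|$, and the second bound follows.
\epf

Write $Y_x(z)=Y_y+(Y_x(z)-Y_y)$, and use the Cauchy--Schwarz inequality, (\ref{3.1}), (\ref{4.1}) and Lemma \ref{l5.1}. For $0<\theta\le\ga$ and $|z|\le 2$ we get
\begin{equation}\label{5.3}
\EE e^{\theta Y_x(z)}\le C\exp\Bigl(\theta\,\EE\bigl(Y_x(z)-Y_y\bigr)+C\theta^2\dist(x,y)\Bigr).
\end{equation}
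This holds for each regular Liouville measure on $M$. It also holds for $P_{\Om,h}$ with $h$ subharmonic, provided $\psi_x(\overline D_3)$ and $\psi_y(\overline D_3)$ lie in $\Om$.

\begin{proposition}\label{p5.2}
Let $\Om$ be a full region. Let $h$ be smooth on $\overline\Om$, with $h=s$ on $\pa\Om$ and $0\le\Delta h\le\frac14Q\lambda^2$. Then the mean of $P_{\Om,h}$ satisfies $m\ge s-C$.
\end{proposition}

\pf Here $n$ is bounded, so $m$ is continuous on $\overline\Om$ and equals $s$ on $\pa\Om$. Suppose $b=\max(s-m)>0$ is attained at $x\in\Om$, and write $\tau=\tau(x)$. The function $s-m$ cannot be strictly subharmonic near $x$. So (\ref{2.4}), (\ref{5.1}) and (\ref{5.2}) give
\begin{equation}\label{5.4}
\operatorname*{ess\,lim\,sup}_{z\to0}n^x(z)\ge c\tau^{-2},\qquad m^x(0)\le C-\ep\tau-b .
\end{equation}

First suppose $\psi_x(\overline D_3)\not\subset\Om$. By Lemma \ref{l5.1}, $\operatorname{Var}_0Y_x\le C$. In the chart $\psi_x$, with $G_\Om$ extended by zero, $G_\Om(z,w)+\log|z-w|$ is subharmonic in each variable. Hence $\log R^x_\Om(0)\le\operatorname{Var}_0Y_x+C\le C$. The inequality in (\ref{2.4}) now gives $c\tau^{-2}\le Ce^{-\ga(\ep\tau+b)}$, so $b\le C$.

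Now suppose $\psi_x(\overline D_3)\subset\Om$. By (\ref{3.1}), $\Delta m^x\le C$ on $D_2$. Also $z\mapsto\EE e^{\theta Y_x(z)}$ is continuous. So (\ref{3.1}) and (\ref{5.4}) yield
\begin{equation}\label{5.5}
\EE Y_x\le C-\ep\tau-b,\qquad \EE e^{\theta Y_x}\ge c\tau^{-2}\quad(0<\theta\le\ga).
\end{equation}
We claim that
\begin{equation}\label{5.6}
\EE e^{\theta Y_x}\le C\exp(-\theta\ep\tau+C\theta^2\tau).
\end{equation}
Choose $y\in M_0$ with $\dist(x,y)\le C\tau$. If $\psi_y(\overline D_3)\subset\Om$, then
\[
\EE Y_y\ge m^y(0)\ge s^y(0)-b\ge-C-b,
\]
and (\ref{5.3}) gives the claim. If not, Lemma \ref{l5.1} gives $\operatorname{Var}_0Y_x\le C\tau$, and the claim follows from Lemma \ref{l2.1} b).

Fix $\theta$ so small that the exponent in (\ref{5.6}) is at most $-\theta\ep\tau/2$. Comparison with (\ref{5.5}) shows that $\tau\le C$. Then $\EE e^{\theta Y_x}\ge c$, while $\EE e^{2\theta Y_x}\le C$. By (\ref{2.7}), $\EE|Y_x|\le C$. The first part of (\ref{5.5}) now gives $b\le C$.
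\epf

\noindent{\bf Proof of Theorem \ref{t1}:} Take a full region $\Om\Supset\Om_k'$, and let $h_0$ be harmonic on $\Om$ with boundary values $s$. Then $\beta_k\succeq P_{\Om,h_0}$, so the mean of $\beta_k$ is at least $s-C$. With (\ref{3.1}) this bounds $\EE|Y_x|$ for fixed $x$ and all large $k$. Thus we are in case 1) of Proposition \ref{p4.2}, and $m_M\ge s-C$. Proposition \ref{p3.1} gives $m_M^x(0)\le C$, that is, $m_M\le Q\log(\lambda\tau)+C$. This proves (\ref{1.4}). The remaining assertions are in Proposition \ref{p4.2}.
\epf

We allowed $\Delta h\ne0$ above in order to obtain the following estimate.

\begin{corollary}\label{c5.3}
There is $\theta>0$ such that, for any $x_1,\dots,x_q\in M_0$ with disjoint charts $\psi_{x_i}(D_3)$, we have under $\nu_M$
\[
\EE\exp\Bigl(-\theta\sum Y_{x_i}\Bigr)\le C^q .
\]
\end{corollary}

\pf Up to an additive constant, $\Sigma=\sum Y_{x_i}$ is $\langle\ph,\eta\rangle$, with $0\le\eta\le C\lambda^2$. Take $\Om,h_0$ as in the last proof. Weighting $P_{\Om,h_0}$ by $e^{-\theta\Sigma}$ produces $P_{\Om,h}$, with $h=h_0-\theta G_\Om\eta$. Proposition \ref{p5.2} applies to $h$ if $\theta$ is small. So
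\[
\bigl(\EE_{h_0}e^{-\theta\Sigma}\bigr)^{-1}=\EE_he^{\theta\Sigma}\ge e^{\theta\EE_h\Sigma}\ge C^{-q}.
\]
Since $e^{-\theta\Sigma}$ is decreasing, the bound passes to $\beta_k$, and then to $\nu_M$.
\epf

\section{Completeness when there are no punctures}

We need the following facts about the Liouville quantum gravity metric \cite{DDDF,GM1,GM2}. It is a length metric, determined locally and measurably by the field, and it induces the usual topology. It is invariant under (\ref{1.3}). Adding a continuous function $f$ to the field multiplies the length element by $e^{\xi f}$, where $\xi=\xi(\ga)>0$. These facts hold for the free field, and so, by local equivalence, they define the metric on $M$ under any Liouville measure.

\begin{proposition}\label{p6.1}
If $M$ has no punctures, then $\nu_M$ is complete.
\end{proposition}

\pf We use a Peierls argument. For a field on $D_3$, let $\ell>0$ be the infimum of the lengths of paths crossing the annulus $\{1/2\le|z|\le1\}$. Given $A,a>0$, there is $\delta>0$ such that
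\begin{equation}\label{6.1}
P_{D_3,h}\bigl(\ell<\delta,\ Y(0)>-A\bigr)\le a\quad\mbox{for all admissible harmonic }h .
\end{equation}
Indeed, suppose this fails for $h_j$ and $\delta_j\to0$. By (\ref{3.1}) and (\ref{2.7}), the laws of $Y(0)$ are tight. Proposition \ref{p3.3} then gives a Liouville measure on $D_3$ under which $\ell=0$ with probability at least $a$, a contradiction.

Choose a uniformly separated set $\{x_i\}\subset M_0$ such that the disks $U_i=\psi_{x_i}(D_{1/2})$ cover $M_0$. Join $i$ and $j$ by an edge if $\psi_{x_i}(\overline D_3)$ and $\psi_{x_j}(\overline D_3)$ intersect, or if both meet the same component of $M\setminus M_0$. Each such component is a relatively compact cylinder, with two boundary circles of bounded length. So the degree of the graph is at most some constant $d$. Let $\ell_i$ be the quantity $\ell$ in the chart $\psi_{x_i}$, and call $i$ {\it bad} if $\ell_i<\delta$.

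Given $a$, Corollary \ref{c5.3} lets us choose $A$ so that, for any $q$ pairwise nonadjacent vertices, the probability that all have $Y_{x_i}\le-A$ is at most $a^q$. Choose $\delta$ by (\ref{6.1}). On a union of disks with disjoint closures, $\nu_M$ is a mixture of product measures. So the probability that all $q$ vertices are bad and have $Y_{x_i}>-A$ is also at most $a^q$. If all are bad, at least half are of one of these two kinds. Hence all are bad with probability at most $2(2\sqrt a)^q$.

A self-avoiding path with $k$ vertices contains at least $k/(d+1)$ pairwise nonadjacent ones, and at most $d^k$ such paths start at a given vertex. For small $a$, therefore, almost surely there is no infinite self-avoiding path of bad vertices.

Suppose some curve of finite length leaves every compact set. The indices $i$ for which it meets $U_i$ form an infinite connected subgraph. The curve crosses the corresponding annuli, which have bounded overlap, so $\sum\ell_i<\infty$ over this subgraph. All but finitely many of its vertices are thus bad, and it contains an infinite self-avoiding path of bad vertices. Hence almost surely no such curve exists, and the metric is complete.
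\epf

\section{Uniqueness of the complete measure}

We begin with a reduction to regular measures, and an upper bound for lengths. Both are also used in \S8.

\begin{lemma}\label{l7.1}
Every Liouville measure $\nu$ on $M$ is a mixture of regular Liouville measures.
\end{lemma}

\pf Take $\chi_k\in C_0^\infty(\Om_k)$ equal to $1$ on $\Om_{k-1}$. Sample $h$ from a mixing measure for $\nu|_{\Om_k}$, and let $\sigma_k$ be the law of $\chi_k\ph$ under $P_{\Om_k,h}$. These are random probability measures on the Polish space $H^{-1}_{\rm loc}(M)$. Their expectations converge weakly to $\nu$, so their laws are tight. Passing to a subsequence and using Skorokhod's theorem, we may assume $\sigma_k\to\sigma$ weakly, almost surely, with $\EE\sigma=\nu$. By Proposition \ref{p3.3}, almost every $\sigma$ is a regular Liouville measure.
\epf

For a field on $D_1$, let $\cL$ be the diameter of $\overline D_{1/4}$, measured with paths in $D_{1/2}$. For the free field, $\cL$ has a finite moment of some positive order \cite[\S3]{DFGPS}. (The result there is for the whole-plane field. On $D_{1/2}$ this differs from $X_{D_1}$ by a function whose supremum norm has Gaussian tails.) Let $\cL_x$ be this quantity in the chart $\psi_x$.

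\begin{lemma}\label{l7.2}
There is $\theta_0\in(0,\min(\ga,\xi))$ such that, for every Liouville measure on $M$ and $0<\theta\le\theta_0$,
\[
\EE\cL_x^{\theta/\xi}\le C\sup_{|z|\le2}\EE e^{\theta Y_x(z)}\le C .
\]
\end{lemma}

\pf It suffices to treat $P_{D_3,h}$. Apply (\ref{2.3}) with $\Om'=D_1$. The function $\cL$ is increasing, and by (\ref{2.8}), $P_{D_1,h'}$ is dominated by the unweighted law of $h'+X_{D_1}$. Also $\sup_{D_{1/2}}e^{\ga h'}\le CN_{D_1}(h')$. Using (\ref{2.5}) and the subharmonicity of $e^{\theta m}$, we get
\[
\EE\cL^{\theta/\xi}\le C\,\EE N_{D_1}(h')^{\theta/\ga}\le C\sup_{D_1}e^{\theta m}
\le C\int_{D_2}e^{\theta m}\le C\int_{D_2}\EE e^{\theta Y(z)} .
\]
The last expression can be averaged over $h$.
\epf

For the rest of this section, $M$ has no punctures and $\sigma\ne\nu_M$ is a regular Liouville measure, with mean $m$. Constants may depend on $\sigma$. Put $v=m_M-m$. Since $\sigma\preceq\nu_M$, (\ref{4.2}) and (\ref{3.1}) give
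\begin{equation}\label{7.1}
v\ge0,\qquad 0\le\Delta_{\hat g}v\le C .
\end{equation}
Moreover $v\not\equiv0$. Otherwise each $\langle\ph,\eta\rangle$ with $\eta\ge0$ would have the same law under both measures. The joint Laplace transforms of such variables are analytic near $0$, so the measures would coincide. By the maximum principle on the collars, there is a point $x_0\in M_0$ with $v_0=v(x_0)>0$.

\begin{lemma}\label{l7.3}
There is $\omega>0$ such that, if $x\in M_0$ and $v(x)\ge v_0$, then $\sup_{\psi_x(D_3)}v\ge v(x)+\omega$.
\end{lemma}

\pf If not, take points $x_j$ at which the gain tends to $0$. Let $\sigma_j,\nu_j,v_j$ be $\sigma,\nu_M,v$ in the charts $\psi_{x_j}$. Subharmonicity gives $v_j-v_j(0)\to0$ in $L^1(D_3)$. By (\ref{4.2}),
\begin{equation}\label{7.2}
\EE_{\nu_j}\cA(f)-\EE_{\sigma_j}\cA(f)\to0,\qquad0\le f\in C_0^\infty(D_1).
\end{equation}
By (\ref{1.4}), (\ref{3.1}) and Proposition \ref{p3.3}, we may assume $\nu_j\to\nu_\infty$, a Liouville measure on $D_3$. Then $\liminf\EE_{\sigma_j}\cA(D_1)>0$. By (\ref{3.1}) and (\ref{2.7}), there are $z_j\in D_1$ with $\EE_{\sigma_j}|Y(z_j)|\le C$. Hence $v_j(0)$ is bounded, and so is $\EE_{\sigma_j}|Y(0)|$. We may thus assume $\sigma_j\to\sigma_\infty$ as well. The means of $Y(0)$ under the two limits differ by at least $v_0$.

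On the other hand, $-e^{-t}$ and $t+e^{-t}$ are both increasing for $t\ge0$. So domination and (\ref{7.2}) show that $e^{-\cA(f)}$ has the same expectation under $\sigma_\infty$ and $\nu_\infty$. Thus $\cA|_{D_1}$ has the same law under both. By the theorem of Berestycki, Sheffield and Sun \cite{BSS}, the free field on a disk is almost surely a measurable function of its area measure there. By local equivalence, the same function recovers the field under both limits. So $\sigma_\infty=\nu_\infty$ on $D_1$, a contradiction.
\epf

\begin{proposition}\label{p7.4}
Under $\sigma$ the metric is almost surely incomplete.
\end{proposition}

\pf We construct a deterministic curve along which the mean decreases linearly. Suppose $x\in M_0$ and $v(x)\ge v_0$. Take $x'\in\psi_x(\overline D_3)$ with $v(x')\ge v(x)+\omega$. If $x'\in M_0$, we move to $x'$. Otherwise $x'$ lies in a component $(\RR/\ZZ)\times(0,L)$ of $M\setminus M_0$, at a height $t\le C$ from one end. Let $v_1,v_2$ be the maxima of $v$ on that end and on the other end. Then
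\[
v(x)+\omega\le(1-t/L)\,v_1+(t/L)\,v_2 .
\]
So either $v_1\ge v(x)+\omega/2$ or $v_2\ge v(x)+\omega L/(2t)$, and we move to the corresponding maximum point. In every case we reach a point of $M_0$ along an arc of some $\hat g$-length $l$, and $v$ has increased by at least $c(1+l)$. Apart from pieces of bounded length, the arc consists of at most one straight crossing of a collar.

Start at $x_0$ and repeat. We obtain a curve $\Gamma(u)$, parametrized by $\hat g$-arclength, with $v\ge cu$ at the junctions. Since $v\to\infty$ at the junctions, it is defined for all $u\ge0$. By (\ref{7.1}) and Harnack's inequality, $v\ge cu-C$ within bounded distance of a junction. Proposition \ref{p3.1} bounds $m_M$ from above, so $m\le C-cu$ there, in the charts $\psi_y$. On a collar crossed by $\Gamma$, $m$ is subharmonic in the flat coordinate, and so lies below the linear interpolation of its bounds at the two ends. Altogether,
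\[
m^{\Gamma(u)}\le C-cu\quad\mbox{on }D_3,\qquad u\ge0 .
\]
In particular $\Gamma$ leaves every compact set.

Put $y_j=\Gamma(j\delta)$, with $\delta$ so small that $y_{j+1}\in\psi_{y_j}(D_{1/4})$. By Lemma \ref{l7.2}, and (\ref{5.3}) with $y=x_0$,
\[
\EE\cL_{y_j}^{\theta/\xi}\le C\exp(-c\theta j+C\theta^2j).
\]
For small $\theta$ this is summable. Hence $\sum\cL_{y_j}<\infty$ almost surely, and $(y_j)$ is a Cauchy sequence with no limit in $M$.
\epf

By Lemma \ref{l7.1}, a complete Liouville measure is a mixture of complete regular ones. So on a surface without punctures it must be $\nu_M$.

\section{Punctures}

The following result finishes the proof of Theorem \ref{t2}. The mechanism is repulsion of the field from its upper bound. It is familiar from insertions at the Seiberg bound \cite{DKRV2}.

\begin{proposition}\label{p8.1}
If $M$ has a puncture, then under every Liouville measure on $M$ the metric is almost surely incomplete.
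\end{proposition}

\pf By Theorem \ref{t1} and Lemma \ref{l7.1}, we may assume that $D_1$ covers $M$ and that the measure is regular. Constants may depend on the measure. Work in the flat coordinate on the cusp $(\RR/\ZZ)\times[3,\infty)$, where $m\le C$ and $n\le C$. Let $\bar m(t),\bar n(t)$ be the averages over circles. Then $\bar m''=2\pi\ga\bar n$. Being convex and bounded above, $\bar m$ is nonincreasing.

We first show that
\begin{equation}\label{8.1}
\int_L^\infty\bar n\,dt\le CL^{-1/3}.
\end{equation}
Suppose $\bar m'(t)\le-t^{-1/3}$. Convexity gives $\bar m(t)\le C-t^{2/3}$. Harnack's inequality for $C-m$ then gives $m\le C-ct^{2/3}$ within bounded distance of that circle. Apply (\ref{3.1}) and (\ref{5.3}), with $y$ fixed and $\theta$ a small multiple of $t^{-1/3}$. This yields $\bar n(t)\le C\exp(-ct^{1/3})$ for almost every such $t$. The remaining $t\ge L$ lie in an interval on which $-L^{-1/3}<\bar m'\le0$, so they contribute at most $L^{-1/3}$ to $\int\bar m''$. This proves (\ref{8.1}).

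Take equally spaced points $y_j$ on a vertical ray, with $y_{j+1}\in\psi_{y_j}(D_{1/4})$. For large $L$ put
\[
S_L=\xi^{-1}\log\sum\cL_{y_j},
\]
the sum being over the points with height in $[L,2L]$. By Lemma \ref{l7.2},
\begin{equation}\label{8.2}
\PP(S_L>L^{1/6})\le CL\exp(-\theta_0L^{1/6}).
\end{equation}
Choose a smooth $f(t)\in[0,1]$, supported in $[L/2,3L]$, equal to $1$ on the charts at these points, with $\|f\|^2\le C/L$. Then $S_L(\ph+af)=S_L(\ph)+a$.

Let $W=-\langle\ph,\Delta f\rangle/2\pi$. Its mean is $-\ga\int fn\ge-CL^{-1/3}$, by (\ref{8.1}). By (\ref{4.1}), $W\ge-CL^{-1/3}$ outside an event of probability at most $\exp(-cL^{1/3})$. For $a\ge0$ and local $\Phi\ge0$, the Cameron--Martin formula gives
\[
\EE\,\Phi(\ph+af)\ge\EE\bigl[\Phi(\ph)\,e^{aW-a^2\|f\|^2/2}\bigr].
\]
Indeed, this holds for each $P_{\Om,h}$ with $h$ harmonic and $\Om$ large, because $\cA_{\ph-af}\le\cA_\ph$. Hence, for $0\le a\le L^{1/3}$,
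\[
\PP(|S_L+a|\le L^{1/6})\ge c\Bigl(\PP(|S_L|\le L^{1/6})-\exp(-cL^{1/3})\Bigr).
\]
As $a$ runs over the multiples of $3L^{1/6}$, the events on the left are disjoint. Therefore $\PP(|S_L|\le L^{1/6})\le CL^{-1/6}$.

Combine this with (\ref{8.2}), and apply the Borel--Cantelli lemma along $L=2^k$. Almost surely $S_L<-L^{1/6}$ for all large such $L$. Thus $\sum\cL_{y_j}<\infty$, and the puncture is at finite distance.
\epf

\end{document}
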